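\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title[Polynomial generation of the Johnson kernel]{The Johnson kernel is generated by polynomially many Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{mainSg1}}
\newtheorem*{thmB}{Theorem \ref{mainSg}}
\newtheorem*{thmC}{Theorem \ref{mainIA}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PB}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Mon}{\mathfrak{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\IA}{\mathrm{IA}}
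\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\begin{abstract}
The Johnson kernel of a surface of genus $g\ge 4$ is finitely generated, but the known generating sets have size exponential in $g^3$. We prove that there is an absolute constant $d$ such that the Johnson kernel is generated by the Johnson kernels of the $\binom{g}{d}$ subsurfaces spanned by $d$ of $g$ fixed handles. It is therefore generated by polynomially many Dehn twists along bounding simple closed curves. We prove the corresponding results for every term of the lower central series of the IA-automorphism group of a free group.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma_g$ be a closed oriented surface of genus $g$, and let $\Sigma_{g,1}$ be a compact oriented surface of genus $g$ with one boundary component. We write $\I_g$ and $\I_{g,1}$ for their Torelli groups. The \emph{Johnson kernels} $\K_g\subset\I_g$ and $\K_{g,1}\subset \I_{g,1}$ are the subgroups generated by the Dehn twists along bounding simple closed curves. By Johnson \cite{jo,jo2}, for $g\ge3$ there is an exact sequence
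\[
1\longrightarrow \K_{g,1}\longrightarrow \I_{g,1}\xrightarrow{\ \tau\ }\wedge^3H\longrightarrow 1,
\qquad H=H_1(\Sigma_{g,1};\Z).
\]

This paper concerns the number of elements needed to generate the Johnson kernel. We write $\rk G$ for the least number of generators of a group $G$. For the Torelli group the order of growth is known. Johnson \cite{jo1} gave a finite generating set of size exponential in $g$. Putman \cite{pu} later gave one of cubic size, which is the order of the first Betti number.

Progress on $\K_g$ came later. When Sakasai \cite{sa} computed the cup products of the classes given by the second Johnson homomorphism, $\K_g$ was believed to be infinitely generated, and its abelianization was unknown. Dimca--Papadima \cite{dp} then showed that $H_1(\K_g;\Q)$ is finite dimensional for $g\ge4$. For $g\ge6$ this space was determined by Dimca--Hain--Papadima \cite{dhp} and Morita--Sakasai--Suzuki \cite{mss}, and its dimension is a polynomial of degree five in $g$. Finite generation of $\K_g$ and $\K_{g,1}$ was proved by Ershov--He \cite{eh} for $g\ge12$ and by Church--Ershov--Putman \cite{cep} for $g\ge4$. Ershov--Franz \cite{ef} made the argument effective for large $g$. Their generating set contains conjugates indexed by the lattice points of a large box in $\wedge^3H$, so its size is exponential in $g^3$. To our knowledge, no subexponential upper bound for $\rk\K_g$ has appeared.

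We give a polynomial bound, as a consequence of a structural statement. Arrange the $g$ handles of $\Sigma_{g,1}$ in a row. For $J\subset[g]:=\{1,\dots,g\}$, let $\Sigma_J$ be the standard subsurface spanned by the handles in $J$, and let $\K_J$ be its Johnson kernel (see Section \ref{subsec:standard}). We will show the following.

\begin{thmA}
There is an integer $d$ such that, for every $g\ge d$, the group $\K_{g,1}$ is generated by the subgroups $\K_J$ with $|J|=d$.
\end{thmA}

\begin{thmB}
There are constants $d$ and $C$ such that, for every $g\ge4$, each of $\K_{g,1}$ and $\K_g$ is generated by at most $Cg^d$ Dehn twists along bounding simple closed curves.
\end{thmB}

Our method also applies to the group $\IA_n$ of automorphisms of the free group $F_n$ which act trivially on its abelianization. There it works at every depth. Let $\Gamma^kG$ denote the $k$-th term of the lower central series of $G$, with $\Gamma^1G=G$. For $J\subset[n]$, let $\IA_J\subset\IA_n$ be the IA-automorphism group of the free factor spanned by the basis elements in $J$.

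\begin{thmC}
For each $k\ge1$ there are constants $d_k$ and $C_k$ with the following properties.
\begin{enumerate}
\item For every $n$, the group $\Gamma^k\IA_n$ is generated by the subgroups $\Gamma^k\IA_J$ with $|J|\le d_k$.
\item If $n\ge d_k$, then every subgroup of $\IA_n$ containing $\Gamma^k\IA_n$ is generated by at most $C_kn^{d_k}$ elements.
\end{enumerate}
\end{thmC}

The exponents that we obtain are very large, and we do not determine the exact order of growth of $\rk\K_g$. For surfaces, our argument does not reach the deeper terms of the Johnson filtration (see Remark \ref{rem:deeper}).

The closest earlier result to Theorem \ref{mainSg1} is due to Church--Putman \cite{cp}. They showed that each term of the Johnson filtration is generated by elements supported on subsurfaces of bounded genus which are standard \emph{in homology}. There are infinitely many such subsurfaces, and their theorem is in effect one about normal generation. In Theorem \ref{mainSg1} no conjugates are allowed. This is what makes it possible to count generators.

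Our strategy is to regard an element of $\K_{g,1}$ as a path in a Cayley graph of $\I_{g,1}$, and to lower the path with respect to a height function on $\wedge^3H$. This kind of peak reduction goes back to Bieri--Strebel \cite{bs} and Bieri--Neumann--Strebel \cite{bns}. The idea of carrying it out with commuting elements of small support comes from \cite{eh,cep}. In \cite{ef} the height is a norm, and the path ends up in a ball whose radius grows with $g$.

We use a different height, which ignores the sizes of the coordinates. The support of a vector in $\wedge^3H$ is a hypergraph on the symplectic basis, and our height is a weighted sum of the squares of its degrees. A large hypergraph contains a large sunflower, in the sense of Erd\H{o}s--Rado \cite{er}. We delete many of its petals using commuting elements of the Torelli group. This creates new nonzero coordinates, but they lie where the degrees are small, so the height goes down. In the end every vertex of the path has a bounded number of nonzero coordinates, the bound being independent of $g$.

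In Section \ref{sec:criterion} we carry out this argument for an abstract group. We check its hypotheses for the Torelli group in Section \ref{sec:boundary}, count generators in Section \ref{sec:closed}, and treat free groups in Section \ref{sec:free}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Standard subsurfaces}\label{subsec:standard}
Take a disk containing $g$ small round disks in a horizontal row. We obtain $\Sigma_{g,1}$ by replacing the $i$-th small disk with a one-holed torus $X_i$, called the $i$-th \emph{handle}. We choose a symplectic basis $a_i,b_i$ of $H_1(X_i)$, in the same way for every $i$. Together these form a symplectic basis of $H$ for the intersection form $\mu$. Let $\M_{g,1}$ be the mapping class group of $\Sigma_{g,1}$ relative to the boundary.

For a nonempty set $J\subset[g]$, join each $X_j$ with $j\in J$ to a horizontal segment below the row by a vertical arc. Let $\Sigma_J$ be a regular neighborhood of the union of these handles, these arcs and the segment. It has genus $|J|$ and one boundary component. Its mapping class group is a subgroup $\M_J\subset\M_{g,1}$, and we put $\M_\emptyset=1$. We also put
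\[
\I_J=\M_J\cap\I_{g,1},\qquad \K_J=\M_J\cap\K_{g,1},\qquad H_J=\langle a_j,b_j\mid j\in J\rangle .
\]
The following facts are visible in the construction.
\begin{itemize}
\item[(S1)] If $J\subset I$, then $\M_J\subset\M_I$. The surface $\Sigma_I$ with its handles is a copy of $\Sigma_{|I|,1}$, in which the $\Sigma_J$ with $J\subset I$ are the standard subsurfaces.
\item[(S2)] If $D\subset[g]$ consists of consecutive integers and $J\cap D=\emptyset$, then $\M_D$ and $\M_J$ commute. Indeed, the segment used for $\Sigma_J$ can be drawn below $\Sigma_D$.
\end{itemize}
We need the following theorem of Church--Putman \cite{cp}, which builds on \cite{pu}. It is used in this form in \cite{eh,cep}.
\begin{itemize}
\item[(S3)] For every $I\subset[g]$, the group $\I_I$ is generated by the subgroups $\I_J$ with $J\subset I$ and $|J|\le3$.
\end{itemize}

\subsection{The Johnson homomorphism}\label{subsec:johnson}
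We recall the properties of $\tau$ that we use \cite{jo,jo2}. It is equivariant, that is,
\[
\tau(fxf^{-1})=f_*\tau(x)\qquad(f\in\M_{g,1},\ x\in\I_{g,1}).
\]
Its restriction to $\I_J$ is the Johnson homomorphism of $\Sigma_J$, and $\tau(\I_J)=\wedge^3H_J$. In particular, for $|J|\ge3$ the group $\K_J$ is the Johnson kernel of $\Sigma_J$. We also recall that $\M_J$ maps onto the symplectic group of $H_J$.

\subsection{Braids of handles}\label{subsec:braids}
Let $\B\subset\M_{g,1}$ be the group of mapping classes which permute the handles, carrying one handle to another by the standard identification. Every permutation of $[g]$ is induced by some element of $\B$. Such an element acts on $H$ by permuting the pairs $(a_i,b_i)$.

Let $\PB\subset\B$ be the subgroup of elements which induce the trivial permutation. It is the image of the mapping class group of the disk with $g$ holes, that is, of the framed pure braid group. Artin's generators of the pure braid group give the following.
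\begin{itemize}
\item[(S4)] The group $\PB$ is generated by the Dehn twists along the curves $\partial\Sigma_J$ with $|J|\le2$. Each of these twists belongs to the corresponding $\K_J$.
\end{itemize}
Two simple closed curves in a disk with holes which enclose the same holes differ by a homeomorphism fixing the boundary pointwise. This gives the following.
\begin{itemize}
\item[(S5)] If $\beta\in\B$ induces the permutation $\pi$, then for each $J$ there is $\rho\in\PB$ with $\beta\I_J\beta^{-1}=\rho\,\I_{\pi(J)}\rho^{-1}$.
\end{itemize}

\section{A criterion for generating a kernel}\label{sec:criterion}

\subsection{Statement of the criterion}\label{subsec:statement}
Throughout this section we fix positive integers $r,q,p,e,c$. All bounds will depend only on these five numbers.

Let $V$ be a finite set, whose elements we call \emph{letters}. Let $\ind:V\to[n]$ be a map whose fibers have at most $q$ elements. We call $\ind(\alpha)$ the \emph{index} of the letter $\alpha$. Let $\Mon$ be a set of $r$-element subsets of $V$, called \emph{monomials}, and let $A$ be the free abelian group with basis $\Mon$. For $v\in A$ we write $v_m$ for the coefficient of $m$, and we put
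\[
\supp v=\{m\in\Mon\mid v_m\ne0\},\qquad |v|=\#\supp v .
\]
For $J\subset[n]$, let $A_J\subset A$ be spanned by the monomials $m$ with $\ind(m)\subset J$.

The example to keep in mind is $A=\wedge^3H$, where the letters are the $a_i$ and $b_i$.

\begin{defn}\label{def:flower}
A \emph{flower} of length $T$ consists of the following data:
\begin{itemize}
\item a set $C\subset V$ with $|C|<r$, possibly empty, called the \emph{core};
\item a set $S\subset[n]\setminus\ind(C)$ of $e$ indices, called \emph{spare};
\item monomials $m_{l,t}\supset C$ for $1\le l\le p$ and $1\le t\le T$.
\end{itemize}
We require that the sets $\ind(m_{l,t}\setminus C)$ be disjoint from one another and from $\ind(C)\cup S$.

An \emph{error} of $m_{l,t}$ is a monomial obtained from $m_{l,t}$ by replacing one or more letters of $C$ with letters of spare index.
\end{defn}

An error contains a letter of spare index, so it is different from every $m_{l,t}$. It does not contain $C$. If $C$ is empty, there are no errors.

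Let $G$ be a group and let $\tau:G\to A$ be a homomorphism. Let $\E=\E^{-1}$ be a generating set of $G$, possibly infinite, such that $|\tau(s)|\le c$ for all $s\in\E$.

\begin{defn}\label{def:flexible}
The triple $(G,\tau,\E)$ is \emph{flexible} if, for every flower and all integers $n_{l,t}$, there are elements $u_{l,t}\in\E$ with the following properties. Here $U_l=u_{l,1}u_{l,2}\cdots u_{l,T}$.
\begin{itemize}
\item[(F1)] $\tau(u_{l,t})-n_{l,t}m_{l,t}$ is a linear combination of errors of $m_{l,t}$.
\item[(F2)] The elements $U_1,\dots,U_p$ commute with one another.
\item[(F3)] Every $s\in\E$ can be written as a product $h_1\cdots h_k$ of elements of $\E$, such that each $h_i$ commutes with at least one $U_l$ and $|\tau(h_1\cdots h_i)|\le c$ for every $i$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:criterion}
There is an integer $R=R(r,q,p,e,c)$ with the following property. Suppose that $n\ge R$ and that $(G,\tau,\E)$ is flexible. Then every element of $\Ker\tau$ is a product $s_1\cdots s_k$ of elements of $\E$ such that $|\tau(s_1\cdots s_i)|\le R$ for every $i$.
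\end{prop}

We prove this in the next three subsections. We will use it through the following consequence.

\begin{cor}\label{cor:criterion}
Under the assumptions of Proposition \ref{prop:criterion}, let $G_J\subset G$ be subgroups indexed by $J\subset[n]$, such that $G_J\subset G_I$ for $J\subset I$ and $\tau(G_J)=A_J$. Suppose that every $s\in\E$ is a product of elements of $\bigcup_{|J|\le d'}G_J$ in which each initial subproduct has image $0$ or $\tau(s)$. Then $\Ker\tau$ is generated by the subgroups $G_J\cap\Ker\tau$ with $|J|\le 2rR+d'$.
\end{cor}

\begin{proof}
Let $x\in\Ker\tau$. Write $x$ as in Proposition \ref{prop:criterion}, and expand each factor as in the hypothesis. We obtain $x=z_1\cdots z_N$, where $z_i\in G_{I_i}$ with $|I_i|\le d'$, and $|\tau(z_1\cdots z_i)|\le R$ for all $i$.

The vector $\tau(z_1\cdots z_i)$ lies in $A_{J_i}$ for some $J_i$ with $|J_i|\le rR$. Choose $y_i\in G_{J_i}$ with $\tau(y_i)=\tau(z_1\cdots z_i)$, taking $y_0=y_N=1$. Then
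\[
x=\prod_{i=1}^N y_{i-1}z_iy_i^{-1},
\]
and the $i$-th factor belongs to $G_{J_{i-1}\cup I_i\cup J_i}\cap\Ker\tau$.
\end{proof}

\subsection{The height function}\label{subsec:height}
We choose constants in the following order. First we put
\begin{gather*}
E=(1+qe)^r,\qquad \theta=\frac{1}{2^{r+2}E},\qquad T=2^{r+2}c\,\theta^{-r},\\
B=2c+2T(E+1),\qquad Z=r+e+2rc+rpT .
\end{gather*}
Each monomial of a flower has at most $E$ errors. Next we put
\[
\Lambda=\theta^{-r}\bigl(r2^r\theta^{-r}+qZ\bigr)+1,\qquad
\lambda_0=1,\qquad \lambda_{j+1}=\Lambda\lambda_j^2\quad(0\le j<r),
\]
and finally
\[
Q=2^r\lambda_rB^2,\qquad R_0=\theta^{-r}Q+1,\qquad
n_0=r+e+r^22^r\theta^{-r}\lambda_r .
\]
The weights $\lambda_j$ increase with $j$, and they satisfy
\begin{equation}\label{eq:lambda}
\Lambda\,\lambda_j\lambda_{j'}\le\lambda_{\max(j,j')+1}\qquad(0\le j,j'<r).
\end{equation}

For $v\in A$ and $Y\subset V$, let $\deg_vY$ be the number of monomials in $\supp v$ which contain $Y$. Thus $\deg_v\emptyset=|v|$. We define the \emph{height} of $v$ to be the nonnegative integer
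\[
\Phi(v)=\sum_{Y\subset V,\ |Y|<r}\lambda_{|Y|}\,(\deg_vY)^2 .
\]
Since $\deg_vY\le|v|$ and $\sum_Y\deg_vY\le2^r|v|$, we have
\begin{equation}\label{eq:compare}
|v|^2\le\Phi(v)\le2^r\lambda_r|v|^2 .
\end{equation}

We now fix $v\in A$ and describe $\Phi$ near $v$. For $|Y|<r$, we call
\[
\sigma(Y)=\lambda_{|Y|}\deg_vY
\]
the \emph{score} of $Y$. Let $\sigma_{\max}$ be the largest score, so that $\sigma_{\max}\ge\sigma(\emptyset)=|v|$. For any monomial $m$ and any $v'\in A$ we put
\[
w(m)=\sum_{Y\subsetneq m}\sigma(Y),\qquad W(v')=\sum_{m\in\supp v'}w(m).
\]
Both are computed from the scores of the fixed vector $v$. Note that $0\le w(m)\le2^r\sigma_{\max}$.

\begin{lem}\label{lem:linear}
If $|v'-v|\le B$ and $|v''-v|\le B$, then
\[
\Phi(v'')-\Phi(v')\le 2\bigl(W(v'')-W(v')\bigr)+Q .
\]
\end{lem}

\begin{proof}
Put $\delta(Y)=\deg_{v'}Y-\deg_vY$. Then $\sum_Y\sigma(Y)\delta(Y)=W(v')-W(v)$, where $Y$ runs over the sets with $|Y|<r$. Expanding the squares gives
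\[
\Phi(v')=\Phi(v)+2\bigl(W(v')-W(v)\bigr)+\sum_Y\lambda_{|Y|}\delta(Y)^2 .
\]
The supports of $v$ and $v'$ differ by at most $B$ monomials. Hence $|\delta(Y)|\le B$ and $\sum_Y|\delta(Y)|\le2^rB$, so the last sum lies between $0$ and $Q$. The same formula holds for $v''$. Subtracting the two formulas proves the lemma.
\end{proof}

\subsection{Finding a flower}\label{subsec:flower}
The next lemma finds a flower whose monomials weigh more than their errors.

\begin{lem}\label{lem:flower}
Suppose that $n\ge n_0$ and $|v|\ge R_0$. Let $\mathfrak N$ be a set of at most $2c$ monomials. Then there are a flower of length $T$ and a number $\sigma\ge\theta^r\sigma_{\max}$ such that, for all $l$ and $t$,
\begin{enumerate}
\item $m_{l,t}\in\supp v\setminus\mathfrak N$ and $w(m_{l,t})\ge\sigma$;
\item the sum of $w(m')$ over all errors $m'$ of $m_{l,t}$ is at most $\sigma/4$.
\end{enumerate}
\end{lem}

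\begin{proof}
We choose in turn the core, the spare indices and the monomials.

\medskip\noindent
\emph{The core.} Start with a set of score $\sigma_{\max}$. If the current set has a proper subset whose score is more than $\theta$ times its own, pass to that subset. This can be done at most $r-1$ times. We arrive at a set $C$ whose score $\sigma:=\sigma(C)$ satisfies
\[
\sigma\ge\theta^{r-1}\sigma_{\max},\qquad
\sigma(Y)\le\theta\sigma\quad\text{for all }Y\subsetneq C .
\]

\medskip\noindent
\emph{The spare indices.} Call a set $Y$ \emph{heavy} if $|Y|<r$ and $\sigma(Y)>\theta\sigma$. A heavy set of size $j$ has degree greater than $\theta^r\sigma_{\max}/\lambda_j$. The degrees of all sets of size $j$ add up to at most $2^r|v|\le2^r\sigma_{\max}$. Therefore
\begin{equation}\label{eq:heavy}
\#\{\text{heavy sets of size }j\}\le2^r\theta^{-r}\lambda_j .
\end{equation}
Since $n\ge n_0$, we can choose a set $S$ of $e$ indices which is disjoint from $\ind(C)$ and from $\ind(Y)$ for every heavy $Y$.

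\medskip\noindent
\emph{The monomials.} For every set $Y$ with $|Y|\le r$ we have
\begin{equation}\label{eq:degree}
\deg_vY\le\sigma_{\max}/\lambda_{|Y|}.
\end{equation}
For $|Y|<r$ this is the definition of $\sigma_{\max}$. For $|Y|=r$ it holds because $\deg_vY\le1$ and $\sigma_{\max}\ge R_0\ge\lambda_r$.

We choose the $m_{l,t}$ one at a time among the monomials of $\supp v$ which contain $C$. The number of these candidates is
\[
\deg_vC\ge\theta^r\sigma_{\max}/\lambda_{|C|}.
\]
At each stage we discard candidates of two kinds.

(a) We discard a candidate if it contains a heavy set $Y$ with $Y\not\supset C$. Such a set $Y$ is not contained in $C$, because no proper subset of $C$ is heavy. Hence $|Y\cup C|>\max(|Y|,|C|)$. By \eqref{eq:heavy}, \eqref{eq:degree} and \eqref{eq:lambda}, the number of candidates discarded in this way is at most
\[
\sum_{j<r}2^r\theta^{-r}\lambda_j\,\frac{\sigma_{\max}}{\lambda_{\max(j,|C|)+1}}
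\le\frac{r2^r\theta^{-r}}{\Lambda}\cdot\frac{\sigma_{\max}}{\lambda_{|C|}} .
\]

(b) Call an index \emph{used} if it lies in $\ind(C)\cup S$, or occurs in a monomial of $\mathfrak N$, or occurs in a monomial already chosen. There are at most $Z$ used indices. We discard a candidate if it contains a letter $\alpha\notin C$ of used index. Applying \eqref{eq:degree} to the sets $C\cup\{\alpha\}$, we see that the number of such candidates is at most
\[
qZ\,\frac{\sigma_{\max}}{\lambda_{|C|+1}}\le\frac{qZ}{\Lambda}\cdot\frac{\sigma_{\max}}{\lambda_{|C|}} .
\]

By the choice of $\Lambda$, the sum of these two bounds is smaller than $\deg_vC$. So a candidate remains at every stage. Rule (b) ensures that we obtain a flower and that no $m_{l,t}$ belongs to $\mathfrak N$. Since $C\subsetneq m_{l,t}$, we have $w(m_{l,t})\ge\sigma$. This proves (1).

Let $m'$ be an error of $m_{l,t}$, and let $Y\subsetneq m'$. If $Y$ contains a letter of spare index, then $Y$ is not heavy, by the choice of $S$. Otherwise $Y\subset m_{l,t}$ and $Y\not\supset C$, so $Y$ is not heavy by rule (a). Hence $w(m')\le2^r\theta\sigma$. There are at most $E$ errors and $2^r\theta E=1/4$, which proves (2).
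\end{proof}

\subsection{Removing a peak}\label{subsec:peak}
A \emph{path} is a finite sequence of elements of $G$ in which each term is obtained from the preceding one by right multiplication by an element of $\E$. The height of $x\in G$ is defined to be $\Phi(\tau(x))$.

\begin{lem}\label{lem:peak}
Suppose that $n\ge n_0$ and that $(G,\tau,\E)$ is flexible. Let $y,x,y'$ be a path such that $|\tau(x)|\ge R_0$ and neither $y$ nor $y'$ is higher than $x$. Then there is a path from $y$ to $y'$ all of whose interior vertices are strictly lower than $x$.
\end{lem}

\begin{proof}
Write $x=ys$ and $y'=xs'$ with $s,s'\in\E$, and put $v=\tau(x)$. Apply Lemma \ref{lem:flower} to $v$ and
\[
\mathfrak N=\supp\tau(s)\cup\supp\tau(s').
\]
The resulting number $\sigma$ satisfies $\sigma\ge\theta^rR_0>Q$. Let $u_{l,t}$ and $U_l$ be given by Definition \ref{def:flexible} for the resulting flower and the integers $n_{l,t}=-v_{m_{l,t}}$.

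We first record the effect of these elements. Suppose that $v'\in A$ has the same coefficients as $v$ at all the $m_{l,t}$. Adding $\tau(u_{l,t})$ to $v'$ removes $m_{l,t}$ from the support, and it can add only errors of $m_{l,t}$ to the support. It does not change the coefficients of the other monomials of the flower. So if $v''$ is obtained from $v'$ by adding $\tau(u_{l,t})$ for $N$ distinct pairs $(l,t)$, then Lemma \ref{lem:flower} gives
\begin{equation}\label{eq:drop}
W(v'')\le W(v')-\tfrac34N\sigma .
\end{equation}
Every vector considered below differs from $v$ in at most $2c+2T(E+1)=B$ coordinates, so Lemma \ref{lem:linear} applies to all of them.

\medskip\noindent
\emph{Step 1: from $y$ to $yU_1$, and from $y'$ to $y'U_1$.} No $m_{l,t}$ lies in $\mathfrak N$, so \eqref{eq:drop} applies to $v'=\tau(y)$. For $1\le t\le T$ we obtain
\[
\Phi\bigl(\tau(y\,u_{1,1}\cdots u_{1,t})\bigr)-\Phi(\tau(y))\le-\tfrac32t\sigma+Q<0 .
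\]
Hence $y$ is joined to $yU_1$ by a path whose vertices other than $y$ are strictly lower than $x$. The same holds for $y'$ and $y'U_1$.

\medskip\noindent
\emph{Step 2: a family of low vertices.} Let $z\in G$ satisfy $|\tau(z)-v|\le2c$. Let $l\ne l'$ and $0\le t\le T$. We claim that
\begin{equation}\label{eq:low}
z\,U_l\,u_{l',1}\cdots u_{l',t}
\end{equation}
is strictly lower than $x$. Let $v''$ be its image under $\tau$, and put
\[
v^\flat=v+\tau(U_l\,u_{l',1}\cdots u_{l',t}).
\]
By \eqref{eq:drop} we have $W(v^\flat)\le W(v)-\frac34T\sigma$. The vectors $v''$ and $v^\flat$ differ in at most $2c$ coordinates, and every monomial $m$ satisfies $w(m)\le2^r\sigma_{\max}\le2^r\theta^{-r}\sigma$. Therefore
\[
W(v'')-W(v)\le\bigl(2^{r+1}c\,\theta^{-r}-\tfrac34T\bigr)\sigma=-2^rc\,\theta^{-r}\sigma\le-\sigma .
\]
By Lemma \ref{lem:linear}, $\Phi(v'')-\Phi(v)\le-2\sigma+Q<0$. This proves the claim. In particular $zU_l$ is strictly lower than $x$.

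By (F2) we have $zU_lU_{l'}=zU_{l'}U_l$. Thus $zU_l$ and $zU_{l'}$ are both joined to this element through vertices of the form \eqref{eq:low}. It follows that $zU_1,\dots,zU_p$ are joined to one another by paths strictly lower than $x$.

\medskip\noindent
\emph{Step 3: from $yU_1$ to $y'U_1$.} Expand $s$ and $s'$ by (F3). This gives a path
\[
y=z_0,\ z_1,\ \dots,\ z_k=y',\qquad z_i=z_{i-1}h_i,
\]
in which $|\tau(z_i)-v|\le2c$ and each $h_i\in\E$ commutes with some $U_l$. For such an $l$ we have
\[
z_iU_l=(z_{i-1}U_l)\,h_i ,
\]
so $z_{i-1}U_l$ and $z_iU_l$ are adjacent. By Step 2, it follows that $z_{i-1}U_1$ is joined to $z_iU_1$ by a path strictly lower than $x$. We concatenate these paths with the two paths of Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Put $\Phi_0=2^r\lambda_rR_0^2$, and let $R$ be an integer with $R\ge\max(n_0,\sqrt{\Phi_0})$. Take a path from $1$ to the given element of $\Ker\tau$. Both of its ends have height $0$.

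Suppose that the greatest height along the path exceeds $\Phi_0$, and let $x$ be a vertex of greatest height. Then $x$ is an interior vertex, and $|\tau(x)|\ge R_0$ by \eqref{eq:compare}. By Lemma \ref{lem:peak} we may replace $x$ with strictly lower vertices. This decreases either the greatest height or the number of vertices at which it is attained.

Heights are nonnegative integers, so after finitely many steps they are all at most $\Phi_0$. By \eqref{eq:compare}, every vertex $z$ of the resulting path satisfies $|\tau(z)|\le\sqrt{\Phi_0}\le R$.
\end{proof}

\section{The case of a surface with a boundary}\label{sec:boundary}

\subsection{Statement for $\K_{g,1}$}

\begin{thm}\label{mainSg1}
There is an integer $d$ such that, for every $g\ge d$, the group $\K_{g,1}$ is generated by the subgroups $\K_J$ with $|J|=d$.
\end{thm}

We apply Section \ref{sec:criterion} with $n=g$ and
\[
r=3,\qquad q=2,\qquad p=4,\qquad e=8,\qquad c=2\cdot46^3 .
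\]
The letters are the elements $a_i$ and $b_i$, both of index $i$. The monomials are all the $3$-element sets of letters. We identify each monomial with the exterior product of its letters, taken in some order. Then $A=\wedge^3H$ and $A_J=\wedge^3H_J$. We take $G=\I_{g,1}$ with the Johnson homomorphism $\tau$, and
\[
\E=\bigcup_{\beta\in\B,\ |J|\le13}\beta\,\I_J\,\beta^{-1}.
\]
This set generates $\I_{g,1}$ by (S3).

\begin{lem}\label{lem:expand}
Every $s\in\E$ satisfies $|\tau(s)|\le26^3$. Moreover, $s$ is a product of elements of $\bigcup_{|J|\le13}\I_J$ in which each initial subproduct has image $0$ or $\tau(s)$.
\end{lem}

\begin{proof}
By (S5) we have $s=\rho x\rho^{-1}$ with $\rho\in\PB$, $x\in\I_J$ and $|J|\le13$. By (S4), $\rho$ is a product of elements of the groups $\K_{J'}$ with $|J'|\le2$. These elements lie in $\Ker\tau$, and $\tau(s)=\tau(x)\in\wedge^3H_J$. Both assertions follow.
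\end{proof}

In the next two subsections we show that $(\I_{g,1},\tau,\E)$ is flexible.

\subsection{Construction of commuting elements}\label{subsec:construct}
Fix a flower and integers $n_{l,t}$. The core $C$ has at most two letters. For $i\in\ind(C)$ and $1\le l\le4$, choose spare indices $\nu(i,l)$, all distinct. Put
\begin{align*}
I_0&=\ind(C)\cup\{\nu(i,l)\mid i\in\ind(C),\ 1\le l\le4\},\\
D_l&=\{\nu(i,l)\mid i\in\ind(C)\}\cup\bigcup_t\ind(m_{l,t}\setminus C).
\end{align*}
Then $|I_0|\le10$, and the sets $D_1,\dots,D_4$ are pairwise disjoint.

Conjugation by an element of $\B$ preserves $\E$. The induced map on $\wedge^3H$ permutes the monomials up to sign, and it carries flowers to flowers and errors to errors. Since $\B$ realizes every permutation of the indices, we may assume that \emph{each $D_l$ consists of consecutive integers}.

For $i\in\ind(C)$ and $1\le l\le4$, consider the vectors
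\[
a_{i,l}=a_i+a_{\nu(i,l)},\qquad
b_{i,l}=b_i-\sum_{l'\ne l}b_{\nu(i,l')}
\]
in $H_{I_0}$. We have $\mu(a_{i,l},b_{i,l})=1$, and $\mu(a_{i,l},b_{i,l'})=1-1=0$ for $l\ne l'$. All the other pairings among them vanish as well. So these vectors extend to a symplectic basis of $H_{I_0}$, and there is $f\in\M_{I_0}$ with
\begin{equation}\label{eq:f}
f_*a_{\nu(i,l)}=a_{i,l},\qquad f_*b_{\nu(i,l)}=b_{i,l}.
\end{equation}
The map $f_*$ fixes every letter whose index is outside $I_0$. If $C$ is empty, we take $f=1$. By (S1), for every $J\subset[g]$ we have
\begin{equation}\label{eq:conj}
f\,\I_J f^{-1}\subset f\,\I_{I_0\cup J}f^{-1}=\I_{I_0\cup J}.
\end{equation}

In the exterior product $m_{l,t}$, replace each core letter $a_i$ by $a_{\nu(i,l)}$ and each core letter $b_i$ by $b_{\nu(i,l)}$. Call the result $\overline m_{l,t}$. Let $J_{l,t}\subset D_l$ be the set of its indices, so that $|J_{l,t}|\le3$. Choose $\overline u_{l,t}\in\I_{J_{l,t}}$ with $\tau(\overline u_{l,t})=n_{l,t}\overline m_{l,t}$, and define
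\[
u_{l,t}=f\,\overline u_{l,t}f^{-1}.
\]

\begin{lem}\label{lem:F12}
The elements $u_{l,t}$ belong to $\E$ and satisfy {\rm(F1)} and {\rm(F2)}. The element $U_l$ commutes with $f\,\I_Jf^{-1}$ whenever $J\cap D_l=\emptyset$.
\end{lem}

\begin{proof}
By \eqref{eq:conj} we have $u_{l,t}\in\I_{I_0\cup J_{l,t}}\subset\E$.

By equivariance, $\tau(u_{l,t})=n_{l,t}f_*\overline m_{l,t}$. By \eqref{eq:f}, the element $f_*\overline m_{l,t}$ is obtained from $m_{l,t}$ by adding to each core letter a linear combination of letters of spare index. Expanding the exterior product gives $m_{l,t}$ plus a combination of its errors. This is (F1).

Finally, $U_l$ lies in $f\,\I_{D_l}f^{-1}$. So (F2) and the last assertion follow from (S2).
\end{proof}

\subsection{Rewriting the generators}\label{subsec:rewrite}

\begin{lem}\label{lem:F3}
The elements $u_{l,t}$ satisfy {\rm(F3)}.
\end{lem}

\begin{proof}
Let $s\in\E$. By Lemma \ref{lem:expand} we can write $s=x_1\cdots x_N$, where $x_j\in\I_{J_j}$ with $|J_j|\le13$, and each $\tau(x_1\cdots x_j)$ is $0$ or $\tau(s)$.

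We have $x_j\in\I_{I_0\cup J_j}=f\,\I_{I_0\cup J_j}f^{-1}$. By (S3), $x_j$ is therefore a product of elements $h$, each of which lies in $f\,\I_Jf^{-1}$ for some $J\subset I_0\cup J_j$ with $|J|\le3$. By \eqref{eq:conj}, such an $h$ lies in $\I_{I_0\cup J}$, and hence in $\E$. The set $J$ misses at least one of the four disjoint sets $D_l$. By Lemma \ref{lem:F12}, $h$ commutes with the corresponding $U_l$.

Substitute these expressions for the $x_j$. Each initial subproduct of the resulting word has image in
\[
\{0,\tau(s)\}+\wedge^3H_{I_0\cup J_j}
\]
for some $j$. Since $|I_0\cup J_j|\le23$, this image has at most $26^3+46^3\le c$ nonzero coordinates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainSg1}]
By Lemmas \ref{lem:F12} and \ref{lem:F3}, the triple $(\I_{g,1},\tau,\E)$ is flexible. Let $R$ be the constant of Proposition \ref{prop:criterion}, which does not depend on $g$, and put $d=6R+13$. Let $g\ge d$. By Lemma \ref{lem:expand}, Corollary \ref{cor:criterion} applies with $G_J=\I_J$ and $d'=13$. Hence $\K_{g,1}=\Ker\tau$ is generated by the groups $\K_J$ with $|J|\le d$. Each of these is contained in one with $|J|=d$.
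\end{proof}

\begin{remark}\label{rem:deeper}
Standard subsurfaces with interleaved index sets intersect each other. We overcame this by braiding the handles, which is harmless because $\PB$ is generated by elements of $\Ker\tau$ involving at most two handles. The group $\PB$ is not contained in any deeper term of the Johnson filtration. This is why the argument for surfaces stops at the Johnson kernel.
\end{remark}

\section{The case of a closed surface and the number of generators}\label{sec:closed}

So far we have not used the finite generation of the Johnson kernel. We now use the theorem of Church--Ershov--Putman \cite{cep} that $\K_{g,1}$ is finitely generated for $g\ge4$.

\begin{thm}\label{mainSg}
There are constants $d$ and $C$ such that, for every $g\ge4$, each of $\K_{g,1}$ and $\K_g$ is generated by at most $Cg^d$ Dehn twists along bounding simple closed curves.
\end{thm}

\begin{proof}
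Let $d$ be as in the proof of Theorem \ref{mainSg1}, so that $d\ge4$. For $h\ge4$, the group $\K_{h,1}$ is finitely generated and is generated by twists along bounding simple closed curves. Hence finitely many of these twists generate it. Let $C$ be a bound for the number needed when $4\le h\le d$.

Let $g>d$. For $|J|=d$ the group $\K_J$ is a copy of $\K_{d,1}$, and a curve which bounds in $\Sigma_J$ also bounds in $\Sigma_{g,1}$. By Theorem \ref{mainSg1}, the group $\K_{g,1}$ is generated by at most $C\binom gd$ such twists.

Every bounding simple closed curve on $\Sigma_g$ can be isotoped off a fixed disk. So capping the boundary gives a surjection $\K_{g,1}\to\K_g$. It sends each of our generators to a twist along a bounding simple closed curve or to the identity.
\end{proof}

For $g\ge6$, the results of \cite{dhp,mss} give
\[
H_1(\K_g;\Q)\cong\Q\oplus[2^2]\oplus[31^2],
\]
where Young diagrams denote irreducible representations of the symplectic group. The dimension of $[31^2]$ is a polynomial of degree five in $g$. Thus the growth of the number of generators is polynomial, both from above and from below.

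\begin{cor}
There are positive constants $C_0$, $C$ and $d$ such that
\[
C_0\,g^5\le\rk\K_g\le\rk\K_{g,1}\le C\,g^d\qquad(g\ge6).
\]
\end{cor}

\section{The case of free groups}\label{sec:free}

\subsection{Statement for $\IA_n$}
Fix a basis of $F_n$. For $J\subset[n]$, let $F_J$ be the free factor spanned by the basis elements in $J$. We regard $\Aut F_J$ as a subgroup of $\Aut F_n$ by letting it fix the remaining basis elements, and we put $\IA_J=\IA_n\cap\Aut F_J$. If $J\cap J'=\emptyset$, then $\Aut F_J$ and $\Aut F_{J'}$ commute. So the difficulty in Remark \ref{rem:deeper} does not arise.

\begin{thm}\label{mainIA}
For each $k\ge1$ there are constants $d_k$ and $C_k$ with the following properties.
\begin{enumerate}
\item For every $n$, the group $\Gamma^k\IA_n$ is generated by the subgroups $\Gamma^k\IA_J$ with $|J|\le d_k$.
\item If $n\ge d_k$, then every subgroup of $\IA_n$ containing $\Gamma^k\IA_n$ is generated by at most $C_kn^{d_k}$ elements.
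\end{enumerate}
\end{thm}

In particular, (2) applies to the terms of the Andreadakis--Johnson filtration. We prove (1) by induction on $k$. For $k=1$ it holds with $d_1=3$, because each of Magnus's generators \cite{ma} of $\IA_n$ involves at most three basis elements. In the next two subsections we assume (1) for $k$ and prove it for $k+1$.

\subsection{An extension with a monomial basis}
Let $L_J$ be the abelianization of $F_J$. It has a basis $\varepsilon_j$ $(j\in J)$, and we write $\varepsilon_j^*$ for the dual basis. The abelianization of $\IA_J$ is $L_J^*\otimes\wedge^2L_J$ (Cohen--Pakianathan, Farb, Kawazumi; see \cite{ka}). Iterated commutators therefore give a surjection
\[
\pi_J:\ A_J:=(L_J^*\otimes L_J\otimes L_J)^{\otimes k}\longrightarrow\Gamma^k\IA_J/\Gamma^{k+1}\IA_J .
\]
It is $\Aut F_J$-equivariant, and it is compatible with injections of index sets. Define
\[
G_J=\bigl\{(x,v)\in\Gamma^k\IA_J\times A_J\ \big|\ \pi_J(v)=x\,\Gamma^{k+1}\IA_J\bigr\}.
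\]
Then $G_J\subset G_I$ for $J\subset I$, and $G_J$ commutes with $G_{J'}$ when $J\cap J'=\emptyset$. The group $\Aut F_J$ acts on $G_I$ for every $I\supset J$, by conjugation on the first factor and naturally on the second.

Put $G=G_{[n]}$ and $A=A_{[n]}$, and let $\tau:G\to A$ be the second projection. Then
\begin{equation}\label{eq:kernelIA}
\tau(G_J)=A_J,\qquad G_J\cap\Ker\tau=\Gamma^{k+1}\IA_J\times\{0\}.
\end{equation}

\begin{lem}\label{lem:genIA}
There is an integer $d_0$, independent of $n$, such that each $G_I$ is generated by the subgroups $G_J$ with $J\subset I$ and $|J|\le d_0$.
\end{lem}

\begin{proof}
The first projection maps $G_I$ onto $\Gamma^k\IA_I$, with kernel $\Ker\pi_I$. By the induction hypothesis, the groups $G_J$ with $J\subset I$ and $|J|\le d_k$ generate $G_I$ modulo this kernel.

The groups $A_J$ form a finitely generated FI-module over $\Z$, and the groups $\Ker\pi_J$ form a submodule of it. By Church--Ellenberg--Farb--Nagpal \cite{cefn}, every submodule of a finitely generated FI-module over a Noetherian ring is finitely generated. Hence $\Ker\pi_I$ is spanned by the groups $\Ker\pi_J$ with $J\subset I$ and $|J|$ bounded independently of $I$.
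\end{proof}

\subsection{Flexibility}
We apply Section \ref{sec:criterion} with
\begin{gather*}
r=q=3k,\qquad p=d_0+1,\qquad e=pr,\\
d'=2r+e+d_0,\qquad c=(r+e+d')^r .
\end{gather*}
A letter is a pair $(j,i)$ with $1\le j\le r$ and $i\in[n]$, and its index is $i$. It stands for $\varepsilon_i$ or $\varepsilon_i^*$ placed in the $j$-th tensor factor. The monomials are the sets with exactly one letter for each $j$. They form the standard basis of $A$. We put
\[
\E=\bigcup_{|J|\le d'}G_J .
\]

\begin{lem}\label{lem:flexIA}
The triple $(G,\tau,\E)$ is flexible.
\end{lem}

\begin{proof}
The set $\E$ generates $G$ by Lemma \ref{lem:genIA}, and $|\tau(s)|\le(d')^r\le c$ for $s\in\E$.

Fix a flower and integers $n_{l,t}$. Choose distinct spare indices $\nu(i,l)$ for $i\in\ind(C)$ and $1\le l\le p$. Define $I_0$ and $D_1,\dots,D_p$ as in Section \ref{subsec:construct}, with $p$ in place of $4$. Then $|I_0|\le r+e$, and the $D_l$ are pairwise disjoint.

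The vectors $\varepsilon_i+\varepsilon_{\nu(i,l)}$ and the covectors $\varepsilon_i^*-\sum_{l'\ne l}\varepsilon^*_{\nu(i,l')}$ are dual to each other. So they extend to dual bases of $L_{I_0}$ and $L_{I_0}^*$. Hence there is $f\in\Aut F_{I_0}$ with
\[
f_*\varepsilon_{\nu(i,l)}=\varepsilon_i+\varepsilon_{\nu(i,l)},\qquad
f_*\varepsilon^*_{\nu(i,l)}=\varepsilon_i^*-\sum_{l'\ne l}\varepsilon^*_{\nu(i,l')} .
\]
For every $J$ we have $f(G_J)\subset f(G_{I_0\cup J})=G_{I_0\cup J}$.

Let $\overline m_{l,t}$ be obtained from $m_{l,t}$ by replacing each core letter $(j,i)$ with $(j,\nu(i,l))$. Let $J_{l,t}\subset D_l$ be its set of indices. Choose $\overline u_{l,t}\in G_{J_{l,t}}$ with $\tau(\overline u_{l,t})=n_{l,t}\overline m_{l,t}$, and put $u_{l,t}=f(\overline u_{l,t})$. Then $u_{l,t}\in G_{I_0\cup J_{l,t}}\subset\E$. Expanding the tensor product $f_*\overline m_{l,t}$ gives (F1). Since $U_l\in f(G_{D_l})$, we also have (F2).

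For (F3), let $s\in G_I$ with $|I|\le d'$. Then $s\in f(G_{I_0\cup I})$. By Lemma \ref{lem:genIA}, $s$ is a product of elements of the groups $f(G_J)$ with $J\subset I_0\cup I$ and $|J|\le d_0$. Each factor lies in $G_{I_0\cup J}\subset\E$. The set $J$ misses one of the $d_0+1$ sets $D_l$, so the factor commutes with that $U_l$. Every initial subproduct has image in $A_{I_0\cup I}$, whose rank is at most $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainIA}]
Let $R$ be given by Proposition \ref{prop:criterion}, and put $d_{k+1}=2rR+d'$. If $n\le d_{k+1}$, then (1) for $k+1$ is trivial. Otherwise it follows from Lemma \ref{lem:flexIA}, Corollary \ref{cor:criterion} and \eqref{eq:kernelIA}. This completes the induction and proves (1).

By \cite{cep}, the group $\Gamma^k\IA_n$ is finitely generated when $n$ is sufficiently large compared with $k$. Statement (1) remains true if $d_k$ is increased. So we may assume that $\Gamma^k\IA_{d_k}$ is finitely generated and that $d_k\ge3k$. For $n\ge d_k$, statement (1) gives
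\[
\rk\Gamma^k\IA_n\le\binom{n}{d_k}\rk\Gamma^k\IA_{d_k}.
\]

The group $\Gamma^j\IA_n/\Gamma^{j+1}\IA_n$ is abelian and is generated by $n^{3j}$ elements. Hence every subgroup of $\IA_n/\Gamma^k\IA_n$ is generated by at most $\sum_{1\le j<k}n^{3j}\le kn^{d_k}$ elements. Adding the two bounds proves (2).
\end{proof}

\begin{thebibliography}{99}

\bibitem{bns} R.~Bieri, W.~D.~Neumann, R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987), 451--477.

\bibitem{bs} R.~Bieri, R.~Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. (3) 41 (1980), 439--464.

\bibitem{cefn} T.~Church, J.~S.~Ellenberg, B.~Farb, R.~Nagpal, \emph{FI-modules over Noetherian rings}, Geom. Topol. 18 (2014), 2951--2984.

\bibitem{cep} T.~Church, M.~Ershov, A.~Putman, \emph{On finite generation of the Johnson filtrations}, J. Eur. Math. Soc. 24 (2022), 2875--2914.

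\bibitem{cp} T.~Church, A.~Putman, \emph{Generating the Johnson filtration}, Geom. Topol. 19 (2015), 2217--2255.

\bibitem{dhp} A.~Dimca, R.~Hain, S.~Papadima, \emph{The abelianization of the Johnson kernel}, J. Eur. Math. Soc. 16 (2014), 805--822.

\bibitem{dp} A.~Dimca, S.~Papadima, \emph{Arithmetic group symmetry and finiteness properties of Torelli groups}, Ann. of Math. (2) 177 (2013), 395--423.

\bibitem{er} P.~Erd\H{o}s, R.~Rado, \emph{Intersection theorems for systems of sets}, J. London Math. Soc. 35 (1960), 85--90.

\bibitem{ef} M.~Ershov, D.~Franz, \emph{Effective finite generation for $[\IA_n,\IA_n]$ and the Johnson kernel}, arXiv:2010.09673.

\bibitem{eh} M.~Ershov, S.~He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math. J. 167 (2018), 1713--1759.

\bibitem{jo} D.~Johnson, \emph{An abelian quotient of the mapping class group $\I_g$}, Math. Ann. 249 (1980), 225--242.

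\bibitem{jo1} D.~Johnson, \emph{The structure of the Torelli group I: A finite set of generators for $\I$}, Ann. of Math. (2) 118 (1983), 423--442.

\bibitem{jo2} D.~Johnson, \emph{The structure of the Torelli group II: A characterization of the group generated by twists on bounding curves}, Topology 24 (1985), 113--126.

\bibitem{ka} N.~Kawazumi, \emph{Cohomological aspects of Magnus expansions}, arXiv:math/0505497.

\bibitem{ma} W.~Magnus, \emph{\"Uber $n$-dimensionale Gittertransformationen}, Acta Math. 64 (1935), 353--367.

\bibitem{mss} S.~Morita, T.~Sakasai, M.~Suzuki, \emph{Torelli group, Johnson kernel, and invariants of homology spheres}, Quantum Topol. 11 (2020), 379--410.

\bibitem{pu} A.~Putman, \emph{Small generating sets for the Torelli group}, Geom. Topol. 16 (2012), 111--125.

\bibitem{sa} T.~Sakasai, \emph{The second Johnson homomorphism and the second rational cohomology of the Johnson kernel}, arXiv:math/0601314.

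\end{thebibliography}

\end{document}
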